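# Random matrix identity for the KPZ equation with arbitrary initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** The one-point Laplace transform of the narrow wedge solution of the KPZ equation is an average over the Airy point process. This is the continuum counterpart of the refined Cauchy identity for Hall–Littlewood polynomials.

We obtain an identity of this kind for arbitrary initial data and for the whole spatial profile at a fixed time. It expresses the Laplace functional of the solution as the expected reciprocal of a determinant. The determinant is built from one matrix-valued process whose eigenvalues are exponentials of the Airy line ensemble. The proof is based on a Brownian motion on triangular complex matrices.

## 1. Introduction

### 1.1. Background

Refined Cauchy and Littlewood identities [KN99], [WZJ16], [Pet21], [Gav21] matter in probability because they compare two models. An observable of a stochastic vertex model, which is not determinantal, has the same expectation as a multiplicative functional of a Schur or Pfaffian Schur measure [Bor18], [BBCW18]. Finding more comparisons of this type is one of the motivations of [Gav21]. We study this problem for the KPZ equation, which is a scaling limit of such vertex models.

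Let $\mathcal Z_f$ solve the stochastic heat equation
$$
\partial_T\mathcal Z=\tfrac12\partial_y^2\mathcal Z+\mathcal Z\dot W,\qquad \mathcal Z(0,\cdot)=f, \tag{1.1}
$$
where $\dot W$ is space-time white noise and $f$ is a nonnegative measure. Then $\log \mathcal Z_f$ is the Cole–Hopf solution of the KPZ equation. For the narrow wedge $f=\delta_0$, the comparison takes the form found by Borodin and Gorin [BoG16]:
$$
\mathbb E\,e^{-\zeta\mathcal Z_{\delta_0}(T,0)}=\mathbb E\prod_{i\ge1}\frac1{1+\zeta e^{(T/2)^{1/3}\mathfrak a_i-T/24}},\qquad \zeta\ge0 . \tag{1.2}
$$
Here $\mathfrak a_1>\mathfrak a_2>\cdots$ is the Airy point process. Identity (1.2) restates the solution of [ACQ11], [SS10]. Gorin and Sodin [GS18] used it to represent $\mathcal Z_{\delta_0}(T,0)$ as a limit of a matrix element of a high power of a random matrix.

Such formulas are tied to special initial conditions. Brownian data were treated in [BCFV15]. For flat data a Fredholm Pfaffian was predicted in [LC12], see also [OQR17].

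At zero temperature the dependence on general initial data is understood. It is given by the formulas of [MQR21], and by the construction of the Airy sheet from the Airy line ensemble in [DOV22]. At positive temperature, [Wu23] relates the fundamental solution of (1.1) to the KPZ line ensemble, which is itself built from (1.1). We know of no earlier exact description of the multi-point law of $\mathcal Z_f(T,\cdot)$ for general $f$.

We show that (1.2) extends to this generality. The right-hand side uses only the Airy line ensemble and independent Gaussian noise.

### 1.2. The identity for arbitrary initial data

Fix $T>0$. Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble [CH14], and put
$$
a_j(s)=(T/2)^{1/3}\mathcal A_j\big(2^{-1/3}T^{-2/3}s\big)-\frac{s^2}{2T}-\frac T{24},\qquad s\in\mathbb R. \tag{1.3}
$$
We regard $e^{a_j(s)}$ as the eigenvalues of a matrix and supply it with eigenvectors. Set
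$$
r_{jl}=\frac1{2\sinh\frac{a_j-a_l}2}\quad(j\ne l),\qquad c_j=\sum_{l\neq j}r_{jl}^2 .
$$
Let $H$ be an infinite Hermitian Brownian motion independent of $a$. For $s\ge0$ define $U(s)$ by the linear equation
$$
dU_{ij}=\sum_{l\ne j}U_{il}\,r_{jl}\,dH_{lj}-\tfrac12c_jU_{ij}\,ds,\qquad U(0)=1. \tag{1.4}
$$
For $s\le0$ use the same equation in the variable $|s|$, with an independent copy of $H$. The solution is constructed in Section 2.2. Put
$$
Y(s)=U(s)\operatorname{diag}\big(e^{a_j(s)}\big)U(s)^*,\qquad X=Y(0)=\operatorname{diag}\big(e^{a_j(0)}\big).
$$

For finite nonnegative measures $f,g$ with compact support in $(-\infty,0]$, define
$$
P=\int Y(-x)\,f(dx),\qquad Q=\int Y(y)\,g(dy),\qquad D_K=\det\big(1+X_K^{-1/2}P_KX_K^{-1/2}Q_K\big). \tag{1.5}
$$
The subscript $K$ denotes the upper left $K\times K$ corner. Thus $f$ sees the process $Y$ to the right of the origin, and $g$ sees it to the left.

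**Theorem 1.1.** *The sequence $D_K^{-1}$ converges almost surely, and*
$$
\mathbb E\exp\Big(-\int\mathcal Z_f(T,y)\,g(dy)\Big)=\mathbb E\Big[\lim_{K\to\infty}D_K^{-1}\Big]. \tag{1.6}
$$
*Equivalently, given $Y$, let $(\varphi_i)_{i\ge1}$ be a centered circular complex Gaussian sequence with covariance matrix $X^{-1/2}PX^{-1/2}$. Then the processes*
$$
y\mapsto \mathcal Z_f(T,y)\qquad\text{and}\qquad y\mapsto\lim_{K\to\infty}\sum_{i,j\le K}\overline{\varphi_i}\,Y_{ij}(y)\,\varphi_j,\qquad y\le0,
$$
*have the same finite-dimensional distributions.*

The support condition is removed by translation and monotone convergence (Section 4.3). So (1.6) determines the transition probabilities of the KPZ equation from every initial condition.

**Remark 1.2.** The right-hand side of (1.6) is a probabilistic representation, like the construction of the Airy sheet in [DOV22]. We do not reduce it to a deterministic Fredholm determinant. We also do not treat the half-space version, which would correspond to the Littlewood identity of [Gav21].

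### 1.3. Sketch of proof

We let a Brownian motion on $N\times N$ triangular complex matrices act on a vector that is forced by white noise of intensity $f$. The squared norm of this vector can be read in two ways.

First, we reveal the coordinates one at a time. The partial squared norms form a Markov chain of profiles, and this chain converges to (1.1) as a space-time field.

Second, we integrate out the forcing. This gives a reciprocal determinant. The logarithms of the squared singular values of the matrix are exactly Dyson's Brownian motion, and the singular vectors follow (1.4). We then pass to the edge of the spectrum. The difficulty is the unbounded matrix $X^{-1/2}$, which we control with an exponential supermartingale.

Several ingredients are classical:

- The radial and angular parts of Brownian motion on positive matrices were studied in [NRW86].
- Its relation to Dyson's Brownian motion and to path transformations appears in [BJ02], [BBO05], [JO06].
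- Integrals like $P$ occur in the matrix Dufresne identities [RV16].
- The random walk of Section 2.2 is the analogue of the eigenvector moment flow of [BY17].

### 1.4. Notation

A complex Brownian motion $W$ satisfies $\mathbb E|dW|^2=ds$. A Hermitian Brownian motion has independent standard real Brownian motions on the diagonal and complex ones above it.

We write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm, $*$ for convolution, and $\langle u,\psi\rangle=\int u\psi$. We fix $L$ so that $f$ and $g$ are supported in $[-L,0]$. Constants $C$ may depend on $T$, $L$ and other fixed data, but never on the large parameter $\kappa$.

### 1.5. Organization of the paper

Section 2 introduces the matrix model and proves a version of (1.6) for finite $N$. Section 3 takes the limit of both sides. Section 4 contains specializations.

## 2. Triangular Brownian motion and the eigenvector flow

### 2.1. Definition of the model

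Until Section 3.3, $f$ is a smooth nonnegative function. Let $\kappa>1$ and $m=\kappa+\frac12$.

Take independent real Brownian motions $B_n$, $n\ge1$, and complex Brownian motions $W_{ln}$, $0\le l<n$, all started at $y=-L$. Let $\Lambda$ be the upper triangular matrix with $\Lambda_{nn}=B_n/2$ and $\Lambda_{ln}=W_{ln}$ for $1\le l<n$. Define
$$
d_yb(x,y)=b(x,y)\Big(d\Lambda(y)+\big(\tfrac18-\tfrac m2\big)dy\Big),\qquad b(x,x)=1. \tag{2.1}
$$
Every upper left corner of $b$ solves this equation by itself, and $b(x,y)b(y,z)=b(x,z)$.

With $W_0=(W_{01},W_{02},\dots)$, consider the row vector
$$
v(y)=\int_{-L}^y\sqrt{f(x)}\,dW_0(x)\,b(x,y),
$$
where the integral is taken conditionally on $b$. We put $v=0$ for $y\le -L$. This vector solves
$$
dv=v\big(d\Lambda+(\tfrac18-\tfrac m2)dy\big)+\sqrt f\,dW_0 .
$$
Set
$$
\xi_n=|v_n|^2,\qquad S_n=f+\xi_1+\dots+\xi_n .
$$
Itô's formula gives
$$
d\xi_n=(S_{n-1}-\kappa\xi_n)\,dy+dM_n,\qquad d\langle M_n\rangle=(\xi_n^2+2\xi_nS_{n-1})\,dy. \tag{2.2}
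$$
The martingale $M_n$ is a stochastic integral against $B_n$ and $(W_{ln})_{l<n}$ only. In particular, the $M_n$ are mutually orthogonal.

We treat $n$ as time. Put
$$
\alpha=1+\frac1\kappa,\qquad \mu=\frac1{\kappa(\kappa+1)},\qquad\sigma^2=(2\kappa+1)\mu^2,\qquad \mathcal Z^\kappa(n\sigma^2,y)=\alpha^{-n}S_n(y+n\mu),
$$
and interpolate $\mathcal Z^\kappa$ linearly in its first argument.

**Theorem 2.1.** *As $\kappa\to\infty$, the field $\mathcal Z^\kappa$ converges in law to $\mathcal Z_f$, locally uniformly on $[0,\infty)\times\mathbb R$.*

The proof is given in Section 3.1.

### 2.2. The eigenvector flow

Let $(a_j)$ be a finite or infinite family of continuous, strictly ordered curves for which all $c_j$ are continuous. We shall see in Section 3.3 that (1.3) is such a family. In this subsection everything is conditional on $a$ and $s\ge0$. The case $s\le0$ is identical.

Let $U^K$ solve (1.4) with all indices restricted to $\{1,\dots,K\}$, but with the full sums $c_j$. Extend $U^K$ by zero. Let $I(s)$ be the minimal Markov chain that jumps from $j$ to $l$ at rate $r_{jl}(s)^2$, and put
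$$
p^K_{ij}(s)=\mathbb P_i\big(I(s)=j,\ \ I\le K\text{ on }[0,s]\big).
$$

**Lemma 2.2.** *For $i\le K\le K'$ we have*
$$
\mathbb E|U^K_{ij}|^2=p^K_{ij},\qquad \mathbb E|U^{K'}_{ij}-U^K_{ij}|^2=p^{K'}_{ij}-p^K_{ij}.
$$

*Proof.* By Itô's formula, the numbers $q_j=\mathbb E\,U^{K'}_{ij}\overline{U^K_{ij}}$, $j\le K$, satisfy
$$
\dot q_j=\sum_{l\le K,\,l\ne j}r_{jl}^2q_l-c_jq_j .
$$
This is the forward equation of the killed chain, so $q_j=p^K_{ij}$. Both claims follow. ∎

Hence each row of $U^K(s)$ converges in $L^2(\mathbb P;\ell^2)$, and we define $U(s)$ as the limit. For $N$ curves it is simply the unitary matrix $U^N(s)$. Lemma 2.2 gives
$$
\sum_j\mathbb E|U_{ij}(s)-U^K_{ij}(s)|^2\le\mathbb P_i\big(I\text{ leaves }\{1,\dots,K\}\text{ by time }L\big),\qquad s\le L. \tag{2.3}
$$
It also gives $\mathbb E\,Y_{ii}(s)=\mathbb E_i\,e^{a_{I(s)}(s)}$.

### 2.3. The identity for finite $N$

Put $N=\lfloor T/\sigma^2\rfloor$ and $\tau=N\mu$. Then $N\sim T\kappa^3/2$ and $\tau\sim T\kappa/2$. We assume $\tau>L$.

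Let $\lambda_1(t)>\dots>\lambda_N(t)$ be Dyson's Brownian motion started from zero, that is, the spectrum of an $N\times N$ Hermitian Brownian motion. Define
$$
a^\kappa_j(s)=\lambda_j(\tau+s)-m(\tau+s)-N\log\alpha,\qquad |s|\le L. \tag{2.4}
$$
Let $D^\kappa_K$ be the determinant (1.5) built from these $N$ curves.

**Proposition 2.3.** *We have*
$$
\mathbb E\exp\Big(-\int\mathcal Z^\kappa(N\sigma^2,y)\,g(dy)\Big)=\mathbb E\,\big(D^\kappa_N\big)^{-1}.
$$

*Proof.* All matrices are now of size $N$.

**Step 1: integrating out the forcing.** For $y\ge-L$ we have $\tau+y>0$, so $S_N(\tau+y)=|v(0)b(0,\tau+y)|^2$. Given $b$, the vector $v(0)$ is circular Gaussian. Hence the left-hand side equals $\mathbb E\,\mathcal D(b)^{-1}$, where
$$
\mathcal D(b)=\det\Big(1+\alpha^{-N}\int b(x,0)^*b(x,0)f(x)\,dx\int b(0,\tau+y)b(0,\tau+y)^*g(dy)\Big).
$$
This determinant does not change when $b(x,y)$ is replaced by $O_xb(x,y)O_y^{-1}$ with unitary matrices $O_x$.

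**Step 2: passing to an isotropic flow.** Let $\Gamma$ be a matrix of independent complex Brownian motions multiplied by $2^{-1/2}$. Let $A(x,y)$, $-L\le x\le y\le\tau$, solve $d_yA=A\,d\Gamma$ with $A(x,x)=1$.

Since $d\Gamma\,d\Gamma=0$, this equation is the same in Stratonovich form, and $A$ solves the mirror equation backwards in $x$. Also $\Gamma+\Gamma^*$ is a Hermitian Brownian motion. Therefore both $y\mapsto A(x,y)A(x,y)^*$ and $s\mapsto A(-s,y)^*A(-s,y)$ are weak solutions of
$$
d\Sigma=\Sigma^{1/2}\big(dH+\tfrac N2dt\big)\Sigma^{1/2}. \tag{2.5}
$$

Let $O$ be an independent Haar unitary matrix. Factor $OA(-L,y)=\beta(y)O_y$, where $O_y$ is unitary and $\beta(y)$ is upper triangular with positive diagonal. Then $\beta\beta^*$ solves (2.5) started from $1$. The same is true for the solution of
$$
d\beta=\beta\Big(d\Lambda+\operatorname{diag}\big(\tfrac18+\tfrac{\rho_n}2\big)dy\Big),\qquad\rho_n=n-\tfrac{N+1}2,
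$$
because $d\Lambda\,d\Lambda^*=\operatorname{diag}(\frac14+N-n)\,dy$. As $\beta$ is determined by $\beta\beta^*$, it has the law of this solution. In particular, $\log\beta_{nn}^2$ is a Brownian motion with drift $\rho_n$.

By the Cameron–Martin formula, weighting the law by a constant multiple of $\prod_n\beta_{nn}(\tau)^{-2\rho_n}$ removes these drifts. Under the weighted law,
$$
e^{-m(y-x)/2}\beta(x)^{-1}\beta(y)=e^{-m(y-x)/2}\,O_xA(x,y)O_y^{-1}
$$
is distributed as $b(x,y)$. So we may replace $b$ in $\mathcal D$ by $e^{-m(y-x)/2}A$. The result does not involve $O$, and we can average the weight over $O$.

Let $\Sigma=\beta(\tau)\beta(\tau)^*$ have eigenvalues $e^{\lambda_j}$, and let $\Sigma^{(n)}$ be its lower right $n\times n$ corner. The weight equals
$$
(\det\Sigma)^{(N-1)/2}\prod_{n<N}\big(\det\Sigma^{(n)}\big)^{-1}.
$$
Under Haar measure, the eigenvalues of the corners are uniformly distributed over the interlacing arrays with top row $(e^{\lambda_j})$ [Bar01]. The volume of this set is a constant times the Vandermonde determinant of the top row. The product over $n<N$ is the Jacobian of passing to logarithms. Hence the averaged weight is
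$$
h(\lambda)=\prod_{i<j}\frac{\lambda_i-\lambda_j}{2\sinh\frac{\lambda_i-\lambda_j}2},
$$
where $e^{\lambda_j}$ are the squared singular values of $A(-L,\tau)$.

**Step 3: eigenvalues and eigenvectors.** Let $e^{\lambda_j(t)}$ be the squared singular values of $A(0,t)$ for $t\le\tau$, and of $A(\tau-t,\tau)$ for $\tau\le t\le\tau+L$. Write $A(0,\tau)A(0,\tau)^*=Ve^{\lambda(\tau)}V^*$ with $V$ unitary, and set
$$
Y(s)=\alpha^{-N}e^{-m(\tau+s)}\times\begin{cases}V^*A(0,\tau+s)A(0,\tau+s)^*V,&s\le0,\\[2pt] e^{\lambda(\tau)/2}V^*A(-s,0)^*A(-s,0)Ve^{\lambda(\tau)/2},&s\ge0.\end{cases}
$$
The eigenvalues of $Y(s)$ are the exponentials of (2.4). Direct substitution shows that $\mathcal D$ equals the determinant (1.5) with $K=N$.

It remains to identify the law of $Y$. First consider the unweighted law. The family $A(-s,0)$ is independent of $A(0,\cdot)$, and its law is invariant under unitary conjugation. So the second line of the definition solves (2.5) from $e^{\lambda(\tau)}$, with noise independent of the first line.

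For a solution of (2.5), Itô's formula applied to the spectral decomposition gives (cf. [NRW86])
$$
d\lambda_j=dH'_{jj}+\frac12\sum_{l\ne j}\coth\frac{\lambda_j-\lambda_l}2\,dt,\qquad dV_j=\sum_{l\ne j}V_l\,r_{jl}\,dH'_{lj}-\tfrac12c_jV_j\,dt .
$$
Here $V_j$ are the eigenvectors with suitably chosen phases, and $H'$ is a Hermitian Brownian motion. The off-diagonal entries of $H'$ are independent of $\lambda$.

Thus, given $\lambda$, the eigenvector matrix solves a left-invariant Stratonovich equation on $U(N)$. The driving process has independent, centered Gaussian increments, so the equation keeps its form under time reversal. This proves that the eigenvectors of $Y$ follow (1.4) on both sides of $s=0$, with independent noises.

Finally, the weight $h(\lambda(\tau+L))$ depends only on the eigenvalues, so it does not affect this conditional law. The generator of $\lambda$ is the Doob transform of $\frac12\nabla^2$ by $\prod_{i<j}\sinh\frac{\lambda_i-\lambda_j}2$, and the Vandermonde determinant is harmonic. So $h$ is a bounded positive eigenfunction of this generator, and the weight changes the drift of $\lambda_j$ to $\sum_{l\ne j}(\lambda_j-\lambda_l)^{-1}$. Hence $\lambda$ becomes Dyson's Brownian motion. ∎

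## 3. The identity for the KPZ equation. Proof

### 3.1. Convergence to the stochastic heat equation

We use the following uniqueness result [BeG97, Proposition 4.11], also stated in [CST18, Section 4]. Suppose that a continuous field $\mathcal Z$ starts from $f$ and has second moments that are bounded on bounded time intervals. Suppose that for every $\psi\in C_c^\infty(\mathbb R)$ both
$$
\mathcal N_T=\langle\mathcal Z(T),\psi\rangle-\langle f,\psi\rangle-\frac12\int_0^T\langle\mathcal Z(t),\psi''\rangle\,dt
\quad\text{and}\quad \mathcal N_T^2-\int_0^T\langle\mathcal Z(t)^2,\psi^2\rangle\,dt
$$
are martingales. Then $\mathcal Z$ has the law of $\mathcal Z_f$.

*Proof of Theorem 2.1.* Put $Z_n=\alpha^{-n}S_n$ and $\widetilde M_n=\kappa^{-1}\alpha^{-n}M_n$. Introduce the probability measures
$$
\chi(x)=\kappa e^{-\kappa x}\mathbf 1_{x>0},\qquad \nu=\frac{\kappa\delta_0+\chi}{\kappa+1}.
$$
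The measure $\nu$ has mean $\mu$, variance $\sigma^2$, and third absolute central moment $O(\kappa^{-4})$. Solving (2.2) gives $\xi_n=\kappa^{-1}\chi*(S_{n-1}+dM_n)$, and hence
$$
Z_n=\nu*Z_{n-1}+\chi*d\widetilde M_n. \tag{3.1}
$$
A direct computation of Fourier transforms shows that $1-|\hat\nu(k)|^2=\sigma^2k^2|\hat\chi(k)|^2$. Summing a geometric series, we obtain
$$
\sigma^2\sum_{j<n}|\hat\nu(k)|^{2j}|\hat\chi(k)|^2=\frac{1-|\hat\nu(k)|^{2n}}{k^2}\le\min\big(n\sigma^2,k^{-2}\big). \tag{3.2}
$$

**Moments.** Let $2\le p\le\kappa$. By (2.2),
$$
\frac d{dy}\mathbb E\,\xi_n^p=p^2\,\mathbb E\,\xi_n^{p-1}S_{n-1}-p\big(\kappa-\tfrac{p-1}2\big)\mathbb E\,\xi_n^p .
$$
Hölder's inequality then gives
$$
\sup_y\|\xi_n(y)\|_p\le\frac{2p}\kappa\sup_y\|S_{n-1}(y)\|_p. \tag{3.3}
$$
So $\omega_n=\sup_y\|Z_n(y)\|_p^2$ is finite, and $\|d\langle\widetilde M_n\rangle/dy\|_{p/2}\le C\sigma^2\omega_{n-1}$.

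Iterating (3.1) from a level $n_0$, we get
$$
Z_n=\nu^{*(n-n_0)}*Z_{n_0}+\sum_{n_0<j\le n}\nu^{*(n-j)}*\chi*d\widetilde M_j. \tag{3.4}
$$
The sum is a stochastic integral in the space variable against orthogonal martingales. The Burkholder–Davis–Gundy inequality, Plancherel's theorem and (3.2) yield
$$
\omega_n\le2\omega_{n_0}+C\sqrt{(n-n_0)\sigma^2}\,\max_{n_0\le j<n}\omega_j .
$$
Applying this on consecutive short time intervals shows that $\omega_n\le C$ as long as $n\sigma^2$ stays bounded.

**Tightness.** The same tools applied to a spatial increment, with $n_0=0$, give
$$
\|Z_n(y)-Z_n(y')\|_p^2\le C|y-y'|+C\int\frac{|1-e^{\mathrm ik(y-y')}|^2}{k^2}\,dk\le C|y-y'|. \tag{3.5}
$$
Now use (3.4) between levels $n_0<n$. The measure $\nu^{*(n-n_0)}$ has mean $(n-n_0)\mu$ and variance $(n-n_0)\sigma^2$. By (3.5) and (3.2),
$$
\|Z_n(y+n\mu)-Z_{n_0}(y+n_0\mu)\|_p\le C\big((n-n_0)\sigma^2\big)^{1/4}.
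$$
Kolmogorov's criterion shows that $\mathcal Z^\kappa$ is tight.

**Identification.** Write $\mathcal Z^\kappa_n=\mathcal Z^\kappa(n\sigma^2,\cdot)$ and $\psi_\kappa(x)=\int\chi(z)\psi(x+z)\,dz$. By (3.1) and Taylor's formula,
$$
\langle\mathcal Z^\kappa_n-\mathcal Z^\kappa_{n-1},\psi\rangle=\frac{\sigma^2}2\langle\mathcal Z^\kappa_{n-1},\psi''\rangle+\Delta_n+O(\kappa^{-4}),\qquad \Delta_n=\int\psi_\kappa(x-n\mu)\,d\widetilde M_n(x).
$$
Here and below, errors are measured in $L^p(\mathbb P)$.

Let $\mathcal F_n$ be generated by the Brownian motions $B_j$, $W_{lj}$ with $j\le n$. The $\Delta_n$ are martingale differences for this filtration, and $\|\Delta_n\|_p\le C\sigma$. Moreover $\mathbb E[\xi_n\mid\mathcal F_{n-1}]=\kappa^{-1}\chi*S_{n-1}$. Using (2.2), (3.3) and then (3.5), we find
$$
\begin{aligned}
\mathbb E[\Delta_n^2\mid\mathcal F_{n-1}]&=\frac2{\alpha^2\kappa^3}\int\psi_\kappa(x-n\mu)^2\,Z_{n-1}(x)\,(\chi*Z_{n-1})(x)\,dx+O(\kappa^{-4})\\
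&=\sigma^2\Big(\big\langle(\mathcal Z^\kappa_{n-1})^2,\psi^2\big\rangle+o(1)\Big).
\end{aligned}
$$
There are $O(\kappa^3)$ steps in a bounded time interval, so the total error vanishes. The moment bounds give uniform integrability. Hence every limit point solves the martingale problem stated above. ∎

### 3.2. Estimates at the edge of the spectrum

We use the convergence of Dyson's Brownian motion to the Airy line ensemble [CH14], in the form of [DOV22, Theorem 2.1]. It states that
$$
N^{1/6}\big(\lambda_j(1+2yN^{-1/3})-2\sqrt N-2yN^{1/6}\big)\longrightarrow\mathcal A_j(y)-y^2
$$
in law, jointly in $j$ and locally uniformly in $y$.

Expanding in $1/m$, with $N=\tau(m^2-\frac14)$, we get
$$
\sqrt{N/\tau}-m\to0,\qquad\sqrt\tau N^{-1/6}\to(T/2)^{1/3},\qquad2\sqrt{N\tau}-m\tau-N\log\alpha\to-\frac T{24},
$$
and also $N\log\alpha=m\tau+O(1)$. By Brownian scaling, the curves (2.4) therefore converge in law to (1.3), uniformly on $[-L,L]$.

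In this subsection we write $a_j$ for $a_j^\kappa$. For $\eta>0$ put
$$
G_s(w)=\sum_j\frac1{w+\mathrm i-a_j(s)},\qquad\Xi(s)=\sup_{w\in\mathbb R}\big(|G_s(w)-m|-\eta|w|\big)\ge0 .
$$

**Lemma 3.1.** *For each $\eta>0$ we have $\mathbb E\,\Xi(s)\le C_\eta$ for all $|s|\le L$ and all large $\kappa$.*

*Proof.* The points $a_j(s)$ form a determinantal process with a Hermitian projection kernel. For a real function $\phi$ with $|\phi|\le1$, the inequality $\det(1+B)\le e^{\operatorname{tr}B}$ gives
$$
\mathbb E\exp\Big(\sum_j\phi(a_j)-\mathbb E\sum_j\phi(a_j)\Big)\le\exp\Big(\mathbb E\sum_j\phi(a_j)^2\Big).
$$
The variance of $\sum_j\phi(a_j)$ is also at most $\mathbb E\sum_j\phi(a_j)^2$.

Put $G=G_s(w)$ and $u=\mathbb EG-m$. Note that $\sum_j|w+\mathrm i-a_j|^{-2}=|\operatorname{Im}G|$. Applying the two bounds to $\pm\operatorname{Re}G$ and $\pm\operatorname{Im}G$, we get
$$
\mathbb E|G-\mathbb EG|^2\le|u|,\qquad\mathbb E\,e^{|G-\mathbb EG|/2}\le2e^{|u|}. \tag{3.6}
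$$

Let $t=\tau+s$ and $z=w+\mathrm i+mt+N\log\alpha$. Integration by parts against the GUE density gives $t\,\mathbb EG^2-z\,\mathbb EG+N=0$. With $z'=z-2mt=w-ms+O(1)$, this reads
$$
tu^2=z'u+\big(z'm+tm^2-N\big)-t\,\mathbb E(G-\mathbb EG)^2 .
$$
Since $tm^2-N=m^2s+\tau/4$, the bracket is $O(\kappa(1+|w|))$. Dividing by $t$, which is of order $\kappa$, and using (3.6), we obtain
$$
|u|^2\le C\big(1+|w|/\kappa\big)|u|+C(1+|w|).
$$
Therefore $|u|\le C\big(\sqrt{1+|w|}+|w|/\kappa\big)$.

If $|w-n|\le1$, then $|G_s(w)-G_s(n)|\le2|\operatorname{Im}G_s(n)|$, so $|G_s(w)-m|\le3|G_s(n)-m|$. By (3.6),
$$
\mathbb E\,e^{\Xi(s)/6}\le2e^{\eta/6}\sum_{n\in\mathbb Z}\exp\Big(\tfrac32|u(n)|-\tfrac\eta6|n|\Big).
$$
The right-hand side is bounded uniformly for large $\kappa$. ∎

The value of $\eta$ is fixed in the next proof. Consider the event
$$
\mathcal E_M=\Big\{\Xi(0)\le M,\quad\int_{-L}^L\Xi(s)\,ds\le M,\quad\max_{|s|\le L}a_1(s)\le M\Big\}.
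$$
Its probability tends to $1$ as $M\to\infty$, uniformly in large $\kappa$.

The interval $[n,n+1]$ contains at most $2|\operatorname{Im}G_0(n)|\le2(\Xi(0)+\eta|n|)$ of the points $a_j(0)$. Hence on the event $\{\Xi(0)\le M,\ a_1(0)\le M\}$ we have a deterministic bound
$$
\sum_{j>K}e^{a_j(0)/6}\le\varepsilon_M(K),\qquad \varepsilon_M(0)<\infty,\qquad\lim_{K\to\infty}\varepsilon_M(K)=0. \tag{3.7}
$$

**Lemma 3.2.** *Run the chain $I$ from $i$ in either direction of time. For $|s|\le L$, $R>0$ and large $\kappa$,*
$$
\mathbb E\big[e^{a_{I(s)}(s)}\mathbf 1_{\mathcal E_M}\,\big|\,a(0)\big]\le C_M\,e^{2a_i(0)/3}, \tag{3.8}
$$
$$
\mathbb P\Big(\mathcal E_M,\ \inf_sa_{I(s)}(s)\le-R\ \Big|\ a(0)\Big)\le C_M\,e^{-R/3-a_i(0)/2}. \tag{3.9}
$$
*Moreover, the random variables $\Theta=\sup_{|s|\le L}\sum_je^{5a_j(s)/6}$ are tight as $\kappa\to\infty$.*

*Proof.* Forward in time, $a_j$ has drift $\sum_{l\ne j}(a_j-a_l)^{-1}-m$. Backward in time, $\lambda$ is the spectrum of a Hermitian Brownian bridge, so $\lambda_j(\tau-s)$ has the additional drift $-\lambda_j/(\tau-s)$. In both directions $a_j$ therefore has unit diffusivity and drift
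$$
\sum_{l\ne j}\frac1{a_j-a_l}-m+O\big(1+|a_j|/\kappa\big).
$$
We write the proof for $s\ge0$.

Let $|\theta|\le5/6$. The drift of $e^{\theta a_I}$, including the compensator of the jumps of $I$, is $e^{\theta a_I}$ times
$$
\sum_{l\ne I}k_\theta(a_I-a_l)-\theta m+O\big(1+|a_I|/\kappa\big),\qquad k_\theta(d)=\frac\theta d+\frac{e^{-\theta d}-1}{4\sinh^2(d/2)}. \tag{3.10}
$$
The poles of the two terms of $k_\theta$ cancel at $d=0$, and the second term decays exponentially at infinity. So
$$
\Big|k_\theta(d)-\frac{\theta d}{1+d^2}\Big|\le\frac C{1+d^2}.
$$
Thus (3.10) is at most $C_0|G_s(a_I)-m|+C(1+|a_I|/\kappa)$, where $C_0$ is an absolute constant. Choose $\eta=1/(12C_0L)$. For large $\kappa$, the expression (3.10) is then at most $C_0\Xi+C+|a_I|/(6L)$.

Let $\theta(s)=\theta_0+s/(6L)$, with $\theta_0=2/3$ or $\theta_0=-1/2$. Since $a_I+|a_I|\le2a_1^+$, the process
$$
\exp\Big(\theta(s)\,a_{I(s)}(s)-\int_0^s\Big(C_0\Xi+C+\frac{a_1^+}{3L}\Big)dt\Big) \tag{3.11}
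$$
is a nonnegative local supermartingale, hence a supermartingale. On $\mathcal E_M$ the integral is at most $C_M$, and $a_I\le M$. The choice $\theta_0=2/3$ gives (3.8). The choice $\theta_0=-1/2$ and the maximal inequality give (3.9).

For the last claim, take $\theta_0=2/3$ and sum the drift inequality over all values $j$ of $I$. The jump terms cancel, because $r_{jl}^2$ is symmetric. So (3.11) remains a supermartingale when $e^{\theta(s)a_I}$ is replaced by $\sum_je^{\theta(s)a_j}$. Its initial value is tight by (3.7), and the maximal inequality shows that $\Theta$ is tight. ∎

### 3.3. Passing to the limit

*Proof of Theorem 1.1.* Fix a sequence $\kappa\to\infty$. Realize the convergence $a^\kappa\to a$ almost surely, and use the same noises in (1.4) for all $\kappa$. Objects built from $a^\kappa$ carry the superscript $\kappa$. In Steps 1 and 2, $f$ and $g$ may be any finite measures on $[-L,0]$.

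**Step 1: convergence of matrix entries.** For $|s|\le L$ we have
$$
e^{5a^\kappa_K(s)/6}\le\frac{\Theta^\kappa}K,\qquad\sum_{j>K}e^{a^\kappa_j(s)}\le\Theta^\kappa\Big(\frac{\Theta^\kappa}K\Big)^{1/5}. \tag{3.12}
$$
By Fatou's lemma, the same bounds hold for the limit, with an almost surely finite $\Theta$.

The limiting curves are continuous and strictly ordered, so $r^\kappa_{jl}\to r_{jl}$ uniformly. Also $r_{jl}^2\le Ce^{a_l-a_j}$ whenever $a_l\le a_j-1$. So (3.12) shows that $c_j$ is continuous, and that $c^\kappa_j\to c_j$ uniformly, in probability.

For fixed $K$, the truncated equation (1.4) is a finite linear system with converging coefficients. By Gronwall's inequality, $U^{\kappa,K}(s)\to U^K(s)$ in $L^2$ conditionally on the curves, uniformly in $s$, in probability. The exit probabilities in (2.3) converge as well.

If $I>K$, then $a^\kappa_I\le-\frac65\log(K/\Theta^\kappa)$. By (3.9), the right-hand side of (2.3) therefore tends to $0$ in probability as $K\to\infty$, uniformly in large $\kappa$. The same then holds for the limiting curves.

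It follows that each row of $U^\kappa(s)$ converges to the corresponding row of $U(s)$ in conditional $L^2(\ell^2)$, uniformly in $s$, in probability. It also follows that the limiting rows are continuous in $s$ in this norm.

By (3.12), $\operatorname{diag}(e^{a^\kappa_j(s)})$ converges in operator norm, uniformly in $s$, in probability. Hence the entries of $P^\kappa$ and $Q^\kappa$ converge in probability to those of $P$ and $Q$. In particular,
$$
D^\kappa_K\to D_K\quad\text{in probability, for each fixed }K. \tag{3.13}
$$

**Step 2: removing the cutoff.** Let $\varphi$ be the Gaussian sequence of Theorem 1.1, and put
$$
|\varphi|_K^2=\sum_{i,j\le K}\overline{\varphi_i}Q_{ij}\varphi_j .
$$
Then $D_K^{-1}=\mathbb E\big[e^{-|\varphi|_K^2}\mid Y\big]$. Since $Q$ is positive semidefinite, the triangle inequality gives
$$
\big||\varphi|_{K'}-|\varphi|_K\big|\le\sum_{K<i\le K'}|\varphi_i|\,Q_{ii}^{1/2}. \tag{3.14}
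$$
The function $x\mapsto e^{-x^2}$ is $1$-Lipschitz. Therefore, for $K'>K$,
$$
\big|D_{K'}^{-1}-D_K^{-1}\big|\le R_K:=\sum_{i>K}\Big(\frac{P_{ii}Q_{ii}}{X_{ii}}\Big)^{1/2}. \tag{3.15}
$$
The same inequality holds for finite $\kappa$.

By (3.8), the expectations of $P^\kappa_{ii}\mathbf 1_{\mathcal E_M}$ and $Q^\kappa_{ii}\mathbf 1_{\mathcal E_M}$ given $a^\kappa(0)$ are at most $C_Me^{2a^\kappa_i(0)/3}$. The Cauchy–Schwarz inequality and (3.7) give
$$
\mathbb E\big[R^\kappa_K\mathbf 1_{\mathcal E_M}\big]\le C_M\,\varepsilon_M(K),
$$
because $\frac23-\frac12=\frac16$. The constant depends on $f$ and $g$ only through their total masses.

So $R_K^\kappa\to0$ in probability as $K\to\infty$, uniformly in large $\kappa$ and in $f,g$ of bounded mass. By Step 1 and Fatou's lemma, the same holds for $R_K$. Since $R_K$ decreases in $K$, it tends to $0$ almost surely.

Thus $D_K^{-1}$ converges almost surely. Moreover, (3.13) and (3.15) imply
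$$
\mathbb E\,(D^\kappa_N)^{-1}\longrightarrow\mathbb E\lim_KD_K^{-1}.
$$
Together with Proposition 2.3 and Theorem 2.1, this proves (1.6) for smooth $f$.

**Step 3: general initial data.** Approximate a finite measure $f$ weakly by smooth densities supported in $[-L-1,0]$.

We have $\mathcal Z_f=\int\mathcal Z_{\delta_x}f(dx)$, and $\mathcal Z_{\delta_x}(T,y)$ is continuous in $(x,y)$ in $L^2$ for $T>0$ (see [AJRS22]). So the left-hand side of (1.6) converges.

By Step 1, the entries of $Y(s)$ are continuous in $s$ in conditional $L^1$. So each $D_K$ converges in probability. The bound on $R_K$ is uniform along the approximation, so the right-hand side converges too. This proves (1.6).

Finally, (3.14) with $g=\delta_y$ shows that the quadratic forms in the second statement of the theorem converge almost surely. For $g=\sum_p\zeta_p\delta_{y_p}$, identity (1.6) says that the two processes have the same joint Laplace transforms. ∎

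## 4. Some specializations of the identity

### 4.1. Reduction to the identity of Borodin and Gorin

Take $f=\delta_0$ and $g=\zeta\delta_0$. Then $P=X$ and $Q=\zeta X$, so $D_K=\prod_{i\le K}(1+\zeta e^{a_i(0)})$, and (1.6) becomes (1.2).

The proof above did not use (1.2). So it also derives the narrow wedge formula of [ACQ11], [SS10] from the edge limit of Dyson's Brownian motion, without the Bethe ansatz or symmetric functions.

### 4.2. Reduction to one observation point

For general $f$ and $g=\zeta\delta_0$, the factors of $X$ cancel. The rates $r_{jl}^2$ are symmetric, so $\mathbb E[\operatorname{tr}Y(s)\mid a]\le\sum_je^{a_j(s)}$, and $P$ is almost surely of trace class. We obtain
$$
\mathbb E\,e^{-\zeta\mathcal Z_f(T,0)}=\mathbb E\det\Big(1+\zeta\int Y(-x)\,f(dx)\Big)^{-1}.
$$
In general, the factors $X^{-1/2}$ in (1.5) couple the initial condition to the observation points. They do not cancel when both $f$ and $g$ are spread out.

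### 4.3. Initial data with unbounded support

Let $f$ be any locally finite nonnegative measure on $\mathbb R$, and let $g$ be finite with compact support. Let $f_L$ be the restriction of $f$ to $[-L,L]$. Then $\mathcal Z_{f_L}$ increases to $\mathcal Z_f$.

Let $D^{(L)}_K$ be the determinant (1.5) for the measures $f_L$ and $g$, both translated by $-L$. Translation invariance of (1.1) and monotone convergence give
$$
\mathbb E\exp\Big(-\int\mathcal Z_f(T,y)\,g(dy)\Big)=\lim_{L\to\infty}\mathbb E\Big[\lim_{K\to\infty}\big(D^{(L)}_K\big)^{-1}\Big].
$$
This describes all multi-point distributions for flat and half-flat data. After conditioning, it also covers any random initial data independent of the noise.
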